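\documentclass{amsart}
\usepackage{amssymb,amsthm,amsmath,mathtools}
\usepackage[top=30truemm,bottom=30truemm,left=25truemm,right=25truemm]{geometry}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Aut}{\mathcal{A}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\Eis}{\mathcal{E}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\re}{\mathrm{Re}}
\newcommand{\supp}{\mathrm{supp}}
\DeclareMathOperator*{\ord}{ord}
\DeclareMathOperator*{\Res}{Res}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{des}[thm]{Desideratum}
\numberwithin{equation}{section}

\title{On the cuspidality of automorphic representations in an $L$-packet}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
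\maketitle
\begin{abstract}
We show that the square-integrable automorphic representations in a global $L$-packet
of a unitary, symplectic or special orthogonal group over a number field
are either all cuspidal or all residual, and we give a criterion which decides between the two cases.
The group need not be quasi-split, and nothing is assumed at the archimedean places.
From the endoscopic classification we use the weak transfer to $\GL_N$, but no property of local $A$-packets.
\end{abstract}

\section{Introduction}
Let $F$ be a number field with adele ring $\A$, and let $E$ be $F$ or a quadratic extension of $F$.
Let $V$ be a non-degenerate symplectic or quadratic space over $E=F$, or a hermitian space over $E \not= F$,
and let $G=G(V)$ be the identity component of its isometry group.
The Witt index of $V$ is arbitrary.
In the results stated in this introduction, quadratic spaces have dimension at least $3$.
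The space $\Aut_2(G)$ of square-integrable automorphic forms is the orthogonal sum
of the space of cusp forms and the space of residual forms.
An irreducible representation $\pi=\otimes_v\pi_v$ is called discrete, cuspidal or residual
if it embeds in the corresponding space.
\par
\vskip 10pt

The first step of the endoscopic classification attaches a parameter to each discrete representation.
For a unitary cuspidal representation $\tau$ of $\GL_k(\A_E)$,
let $\Delta(\tau,b)$ be the Speh representation in the discrete spectrum of $\GL_{kb}(\A_E)$ (see \cite{MW1}).
\begin{des}\label{weak}
Let $V'$ be a space in the Witt tower of $V$, other than the split quadratic plane,
and let $\pi$ be a discrete representation of $G(V')$.
Then there is a formal sum $\psi=\sum_i(\tau_i,b_i)$ of distinct pairs,
with $\tau_i$ (conjugate) self-dual and cuspidal,
such that for almost all $v$ the unramified transfer of $\pi_v$ is the local component of
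\[
\Pi_\psi=\Delta(\tau_1,b_1) \times \dots \times \Delta(\tau_r,b_r).
\]
\end{des}
We call $\psi$ the parameter of $\pi$. It is unique by \cite{JS}.
For quasi-split groups, Desideratum \ref{weak} is a theorem of Arthur \cite{Ar} and Mok \cite{Mo}
(see \cite{AGIKMS} for the hypotheses on which these works rest).
It was extended to all even orthogonal and unitary groups by Chen--Zou \cite[Theorem 2.1]{CZ}.
For non-split odd orthogonal groups, see Ishimoto \cite{Is}.
We assume it throughout.
\par

When $G$ is quasi-split, the multiplicity formula of Arthur and Mok goes on to describe $\Aut_2(G)$ completely.
It does not say which of its constituents are cusp forms.
For $\GL_N$ this is read off from the parameter \cite{MW1}.
For classical groups it is not:
a Saito--Kurokawa packet of $\SO(5)$ can contain both cuspidal and residual members,
and the answer involves a central $L$-value \cite{PS}.
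The most general earlier results are due to M{\oe}glin \cite{M1}, \cite{M2}, \cite{M3}.
For symplectic and odd orthogonal groups, she described the residual representations
in terms of discrete representations of smaller groups.
Her method uses the fine structure of $p$-adic $A$-packets, and it needs hypotheses at the archimedean places,
mainly that the infinitesimal character is regular and integral.
\par
\vskip 10pt

Our main result is that cuspidality, which varies in an $A$-packet, does not vary in an $L$-packet.
This is in contrast with genericity, which singles out one member of an $L$-packet \cite{At}.
\begin{thm}\label{packet}
No representation of $G(\A)$ is both cuspidal and residual.
If $\pi$ and $\pi'$ are discrete representations of $G$, or of two pure inner forms of $G$,
and if $\pi_v$ and $\pi'_v$ have the same $L$-parameter for every $v$,
then $\pi$ is cuspidal if and only if $\pi'$ is cuspidal.
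\end{thm}

It follows from a criterion, which we now state.
Write $\sigma[s]=\sigma|\det|_E^s$.
By the Langlands classification, $\pi_v$ is the unique irreducible quotient of an induced representation
$\pi_v^+ \rtimes \pi_v^{0}$, where $\pi_v^{0}$ is tempered and
$\pi_v^+$ is an irreducible representation of a general linear group all of whose exponents are positive.
Thus $\pi_v^+$ corresponds to the part of the $L$-parameter of $\pi_v$ with positive exponents.
For irreducible representations $\sigma_1,\sigma_2$ of general linear groups over $E_v$,
let $J(\sigma_1[s],\sigma_2) \colon \sigma_1[s] \times \sigma_2 \rightarrow \sigma_2 \times \sigma_1[s]$
be the standard intertwining operator, and put
\[
r(s,\sigma_1,\sigma_2)=\frac{L(s,\sigma_1 \times \sigma_2^\vee)}{L(s+1,\sigma_1 \times \sigma_2^\vee)}.
\]
The symbol $\ord$ always denotes the order of the \emph{pole}, so that it is negative at a zero.
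Let $\pi$ be discrete with parameter $\psi=\sum_i(\tau_i,b_i)$.
For a (conjugate) self-dual cuspidal $\tau$ and an integer $b \geq 2$, put $x=(b-1)/2$ and
\begin{align*}
d_v(\pi;\tau,b) &= \ord_{s=x} r(s,\tau_v,\Pi_{\psi,v}) - \ord_{s=x} J(\tau_v[s],\pi_v^+), \\
D(\pi;\tau,b) &= \sum_v d_v(\pi;\tau,b)
+ \sum_{j \colon b_j=b-1} \bigl(\text{order of vanishing of $L(s,\tau \times \tau_j^\vee)$ at $s=\tfrac12$}\bigr).
\end{align*}
We will see that $d_v(\pi;\tau,b)=0$ when $\pi_v$ has the $L$-parameter of $\Pi_{\psi,v}$,
so that the first sum is finite.
\begin{thm}\label{criterion}
A discrete representation $\pi$ with parameter $\sum_i(\tau_i,b_i)$ is cuspidal if and only if
\[
D(\pi;\tau_i,b_i)>0 \quad\text{for every $i$ with $b_i \geq 2$}.
\]
It is residual if and only if this condition fails.
\end{thm}
The criterion involves general linear groups only.
Together with the multiplicity formula, it determines the cuspidal spectrum of a quasi-split $G$ with multiplicities.
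In the $L$-packet attached to $\psi$ itself, the local terms disappear.
\begin{cor}\label{base}
Suppose that $\pi_v$ has the $L$-parameter of $\Pi_{\psi,v}$ for every $v$.
Then $\pi$ is cuspidal if and only if for every $i$ with $b_i \geq 2$
there exists $j$ such that $b_j=b_i-1$ and $L(\frac12,\tau_i \times \tau_j^\vee)=0$.
\end{cor}

The same method applies to the complete $L$-function $L(s,\tau \times \pi^\vee)$,
formed at every place with the $L$-parameter of $\tau_v$ and the dual of that of $\pi_v$.
Its poles can be multiple when $\pi$ is residual, and so can those of $L(s,\tau \times \Pi_\psi^\vee)$ when $\pi$ is cuspidal.
\begin{thm}\label{simple}
Let $\pi$ be cuspidal, and let $\tau$ be any unitary cuspidal representation of $\GL_k(\A_E)$.
Then every pole of $L(s,\tau \times \pi^\vee)$ in $\re(s) \geq 1/2$ is simple.
\end{thm}
For $k=1$, such a statement was obtained by Yamana \cite{Ya} for the $L$-function of the doubling method.
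For general $k$, these poles were related to Eisenstein series by M{\oe}glin \cite{M4},
again under archimedean hypotheses.
\par
\vskip 10pt

We borrow from Atobe \cite{At} the idea of studying $\pi$ on a bigger group $G'$ with Levi subgroup $\GL_k \times G$.
He evaluates a local intertwining operator at $s=0$.
We look at the global intertwining operator for $\tau[s] \boxtimes \pi$ at $s=(b-1)/2$, where $(\tau,b)$ is a summand of $\psi$.
It is an Euler product, and its order depends only on the $L$-parameters.
If $\pi$ is cuspidal, it has no pole there,
since the residue would have a parameter containing $(\tau,b)$ twice.
(Poles are excluded in the same way in \cite{M3}, \cite{Gr} and \cite{GS}.)
The main point is the converse: a nonzero constant term of $\pi$ creates a pole for some $(\tau,b)$.
The central values in $D$ and the two cases of Proposition \ref{down} below already appear in M{\oe}glin's work.
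By going up to $G'$, we never have to compute the image of an intertwining operator, which is the step that requires local $A$-packets.
\par

We do not give a closed combinatorial formula for $d_v$. See \S\ref{remark} for what is known.

\subsection*{Notations}
For a representation $\sigma$ of a general linear group, $\sigma^*$ is its conjugate dual.
The exponents of an irreducible local $\sigma$ are the real numbers $e_i$ in its Langlands data $\{\delta_i[e_i]\}$,
where the $\delta_i$ are unitary discrete series.
Induction and constant terms are normalized.
Automorphic forms are $K$-finite, and in local arguments at archimedean places we use smooth globalizations.
The order of a meromorphic family of operators is the maximum of the orders of its values on flat sections.

\section{Intertwining operators for classical groups}
In this section, we compute the order of the global intertwining operator in terms of $D(\pi;\tau,b)$.

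\subsection{Parabolic subgroups}
Consider a decomposition
\[
V=X_1 \oplus \dots \oplus X_r \oplus V_0 \oplus X_r^* \oplus \dots \oplus X_1^*,
\]
where $\oplus_i X_i$ and $\oplus_i X_i^*$ are totally isotropic and orthogonal to $V_0$, and $X_i^*$ is dual to $X_i$.
Let $P(X_1,\dots,X_r)$ be the stabilizer of the flag $X_1 \subset X_1 \oplus X_2 \subset \cdots$.
Its Levi subgroup is $\prod_i\GL(X_i) \times G(V_0)$.
Permuting the $X_i$ and replacing some $X_i$ by $X_i^*$ gives parabolic subgroups with the same Levi subgroup.
A representation $\sigma$ of $\GL(X_i)$ becomes $\sigma^*$ when it is regarded as a representation of $\GL(X_i^*)$.
\par

An arrow $P \rightarrow Q$ between two such subgroups stands for the standard intertwining operator
between the representations induced from $P$ and $Q$.
It factors along any chain of parabolic subgroups in which no root changes sign twice.
Locally, it converges on quotients of representations induced from essentially tempered data,
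provided that the exponent is positive on the roots which change sign.
No Weyl group element has to be chosen, so that this applies to $\SO(2n)$ without change.
At a place which splits in $E$, the group $G(V)$ is a general linear group,
and we allow the $E_v$-modules $X_i$ not to be free.
\par

Let $\sigma$ and $\pi$ be representations of $\GL(X)$ and $G(V)$.
We denote the operator $P(X) \rightarrow P(X^*)$ for the representation $\sigma[s] \boxtimes \pi$ and the group
$G'=G(X \oplus V \oplus X^*)$ by $J(\sigma[s] \rtimes \pi)$ in the local case,
and by $M(s,\sigma,\pi)$ in the global case.

\subsection{General linear groups}\label{GL}
In this subsection and the next, we work at one place and omit it from the notation.
Let $N(\sigma_1[s],\sigma_2)$ be the normalized operator,
which is $r(s,\sigma_1,\sigma_2)^{-1}J(\sigma_1[s],\sigma_2)$ up to an $\varepsilon$-factor.
Normalized operators are multiplicative.
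For unitary discrete series $\delta$ and $\delta'$, the operator $N(\delta[s],\delta')$ is holomorphic for $\re(s) \geq 0$.
A local component $\tau$ of a unitary cuspidal representation is of the form $\times_i\delta_i[e_i]$ with $|e_i|<1/2$.
We use two results of M{\oe}glin--Waldspurger, valid at all places.
\begin{itemize}
\item[(N1)]
If $\Pi$ is a product of local components of Speh representations,
then $N(\tau[s],\Pi)$ is holomorphic for $\re(s) \geq 0$
(\cite[I.10]{MW1}, \cite[Proposition 4.2]{MS}).
\item[(N2)]
The operator $N(\Delta(\tau,c)[s],\tau)$ is holomorphic and bijective at $s=(c-1)/2$.
\end{itemize}
For (N2), note that $\Delta(\tau,c)[(c-1)/2]$ is the product over $i$ of the Langlands quotients of
$\delta_i[e_i+c-1] \times \dots \times \delta_i[e_i]$.
Since $|e_i-e_j|<1$, none of them is linked to any $\delta_j[e_j]$ in the sense of \cite[I.6.3]{MW1}.
By the lemma there, the normalized operators in both directions are holomorphic, and they are inverse to each other.

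\begin{lem}\label{nonzero}
For irreducible $\sigma_1,\sigma_2$ and any $s_0$, we have
$\ord_{s=s_0} J(\sigma_1[s],\sigma_2) \geq \ord_{s=s_0} r(s,\sigma_1,\sigma_2)$.
\end{lem}
\begin{proof}
We recall the standard argument.
Let $I_1$ and $I_2$ be the standard modules of $\sigma_1[s_0]$ and $\sigma_2$.
Let $I$ be obtained by merging their factors so that the exponents are non-increasing,
and let a tilde denote the product in the reverse order.
Consider the normalized operators
\[
I \rightarrow I_1 \times I_2 \twoheadrightarrow \sigma_1[s_0] \times \sigma_2
\xrightarrow{N} \sigma_2 \times \sigma_1[s_0] \hookrightarrow \widetilde{I}_2 \times \widetilde{I}_1 \rightarrow \widetilde{I},
\]
and let $s$ vary near $s_0$.
The first and the last arrows only move factors to the right of factors whose exponents are not larger, so they are holomorphic.
The composite is the long operator of $I$, which is nonzero at $s_0$.
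Hence $N$ has no zero at $s_0$.
\end{proof}

\subsection{Local intertwining operators}
The next lemma is the reason why only $L$-parameters matter.
The factorization in its proof is of the same kind as the one used at $s=0$ in \cite{AGIKMS}.

\begin{lem}\label{reduce}
Let $\sigma$ and $\pi$ be irreducible, and suppose that all exponents of $\sigma[s_0]$ are positive.
Then
\[
\ord_{s=s_0} J(\sigma[s] \rtimes \pi)=\ord_{s=s_0} J(\sigma[s],\pi^+).
\]
\end{lem}
\begin{proof}
Write $V=Y \oplus V_0 \oplus Y^*$, so that $\pi$ is the image of $P(Y) \rightarrow P(Y^*)$ for $\pi^+ \boxtimes \pi^0$.
For the representation $\sigma[s] \boxtimes \pi^+ \boxtimes \pi^0$,
we factor the operator $P(X,Y) \rightarrow P(X^*,Y^*)$ in two ways:
\[
P(X,Y) \rightarrow P(X,Y^*) \rightarrow P(X^*,Y^*),
\qquad
P(X,Y) \rightarrow P(Y,X) \rightarrow P(X^*,Y^*).
\]
By the first, it is $J(\sigma[s] \rtimes \pi)$ preceded by a surjection and followed by an injection,
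neither of which depends on $s$. So it has the order of $J(\sigma[s] \rtimes \pi)$.
\par

In the second, the first arrow is induced from $J(\sigma[s],\pi^+)$.
The image of its leading coefficient is $\Sigma \rtimes \pi^0$
for a nonzero subrepresentation $\Sigma$ of $\pi^+ \times \sigma[s_0]$.
The second arrow is the operator $P(X \oplus Y) \rightarrow P(X^* \oplus Y^*)$ for $(\pi^+ \times \sigma[s]) \boxtimes \pi^0$.
It converges near $s_0$, since all exponents are positive.
It is nonzero on $\Sigma \rtimes \pi^0$, as one sees from sections supported in the open cell.
Hence the composite has the order of $J(\sigma[s],\pi^+)$.
\end{proof}

\begin{cor}\label{zero}
If $\pi_v$ has the $L$-parameter of $\Pi_{\psi,v}$, then $d_v(\pi;\tau,b)=0$.
\end{cor}
\begin{proof}
Let $\Pi^+$ be the representation whose Langlands data are those of $\Pi=\Pi_{\psi,v}$ with positive exponents.
Then $\pi_v^+=\Pi^+$.
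The split case of Lemma \ref{reduce}, with one component of $X$ equal to zero, shows that
$J(\tau_v[s],\Pi^+)$ and $J(\tau_v[s],\Pi)$ have the same order at $s=x \geq 1/2$.
This is the order of $r(s,\tau_v,\Pi)$ by (N1) and Lemma \ref{nonzero}.
\end{proof}

The following lemma says that no cancellation occurs on passing to a certain subrepresentation.
For statements of this type on general linear groups, see \cite{LM}.

\begin{lem}\label{sub}
Let $\tau$ be a local component of a (conjugate) self-dual cuspidal representation.
Let $c \geq 1$, $y \geq 1/2$ and $x=y+(c-1)/2$.
If $\pi$ and $\pi_0$ are irreducible and $\pi \subset \Delta(\tau,c)[-y] \rtimes \pi_0$, then
\[
\ord_{s=x} J(\tau[s] \rtimes \pi)=\ord_{s=x} J(\tau[s] \rtimes \pi_0)+\ord_{s=0} L(s,\tau \times \tau^\vee).
\]
\end{lem}
\begin{proof}
Write $V=Y \oplus V_0 \oplus Y^*$ and $\Delta=\Delta(\tau,c)[-y]$.
Then $J(\tau[s] \rtimes \pi)$ is the restriction to $\tau[s] \rtimes \pi$ of the composite
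\[
P(X,Y) \xrightarrow{A(s)} P(Y,X) \xrightarrow{C(s)} P(Y,X^*) \xrightarrow{B(s)} P(X^*,Y)
\]
for $\tau[s] \boxtimes \Delta \boxtimes \pi_0$.
The exponents of $\tau[x]$ are greater than $x-1/2$, and those of $\Delta$ are less than $x-2y+1/2 \leq x-1/2$.
So $A(s)$ converges at $s=x$.
The operator $B(s)$ is induced from $J(\Delta,\tau[-s])$, whose normalizing factor is
$L(s-x,\tau \times \tau^\vee)/L(s-x+c,\tau \times \tau^\vee)$.
By (N2), its order at $x$ is $\ord_{s=0} L(s,\tau \times \tau^\vee)$, and its leading coefficient is injective.
The operator $C(s)$ is induced from the operator $J(\tau[s] \rtimes \pi_0)$ of $G''=G(X \oplus V_0 \oplus X^*)$.
Let $C$ be the leading coefficient of the latter. It is a nonzero $G''$-map.
It remains to show that the map induced from $C$ is nonzero on $A(x)(\tau[x] \rtimes \pi)$.
\par

Let $\bar N$ be the unipotent radical of $P(X^*) \subset G'$, and put $\bar N''=\bar N \cap G''$.
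The domain of integration of $A$ is a subgroup $N_A \cong \Hom(X,Y)$ of $\bar N$,
and the multiplication $N_A \times \bar N'' \rightarrow \bar N$ is a closed embedding.
For $\alpha \in C_c^\infty(\bar N)$, $\xi \in \tau$ and $\varphi \in \pi$,
let $f \in \tau[x] \rtimes \pi$ be the section supported in $P(X)\bar N$ with $f(\bar n)=\alpha(\bar n)\,\xi \otimes \varphi$.
For $\bar n \in \bar N''$ we have
\[
A(x)f(\bar n)=\beta(\bar n)\, \xi \otimes \varphi(1),
\qquad \beta(\bar n)=\int_{N_A}\alpha(n\bar n)\,dn.
\]
Here $\beta$ can be any element of $C_c^\infty(\bar N'')$,
and the vectors $\varphi(1)$ are dense in the irreducible representation $\Delta \boxtimes \pi_0$.
Sections compactly supported in the open cell generate $\tau[x] \rtimes \pi_0$,
since translates of this cell cover the flag variety.
Hence $C$ cannot annihilate the restrictions to $G''$ of all the $A(x)f$.
\end{proof}

\subsection{Global intertwining operators}\label{global}
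Let $R$ be $\mathrm{Sym}^2$ if $V$ is quadratic of odd dimension, $\wedge^2$ in the other cases with $E=F$,
and the appropriate Asai representation if $E \not= F$.
Let $S$ be a large finite set of places.
On sections which are spherical outside $S$, the Gindikin--Karpelevich formula gives
\begin{equation}\label{GK}
M(s,\sigma,\pi)=
\frac{L^S(s,\sigma \times \pi^\vee)}{L^S(s+1,\sigma \times \pi^\vee)} \cdot
\frac{L^S(2s,\sigma,R)}{L^S(2s+1,\sigma,R)} \cdot
\bigotimes_{v \in S}J(\sigma_v[s] \rtimes \pi_v).
\end{equation}
In particular, the order of $M(s,\sigma,\pi)$ does not depend on the automorphic realization of $\pi$.
\par

Let $\tau$ and $\tau'$ be unitary and cuspidal. We recall two facts on the real axis.
\begin{itemize}
\item[(L1)]
The complete function $L(s,\tau \times \tau'^\vee)$ has no zeros outside $0<s<1$.
It has poles only when $\tau \cong \tau'$, and then they are simple poles at $s=0$ and $s=1$
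(\cite{JS}, \cite{Sh}, \cite{MW1}).
\item[(L2)]
The function $L^S(s,\tau,R)$ has neither zeros nor poles for $s \geq 1$, apart from a possible simple pole at $s=1$
(see \cite{Gr}, \cite{GS}).
\end{itemize}
For $b \geq 1$, let $m_\psi(\tau,b)$ be the multiplicity of $(\tau,b)$ in $\psi$.
We also put $m_\psi(\tau,0)=\ord_{s=1}L^S(s,\tau,R) \in \{0,1\}$.

\begin{prop}\label{order}
Let $\pi$ be discrete with parameter $\psi$, let $\tau$ be (conjugate) self-dual and cuspidal, and let $b \geq 2$. Then
\[
\ord_{s=(b-1)/2} M(s,\tau,\pi)=m_\psi(\tau,b)+m_\psi(\tau,b-2)-D(\pi;\tau,b).
\]
\end{prop}
\begin{proof}
Put $x=(b-1)/2$ and $x_j=(b_j-1)/2$. The first factor in \eqref{GK} is
\[
\prod_j\frac{L(s-x_j,\tau \times \tau_j^\vee)}{L(s+x_j+1,\tau \times \tau_j^\vee)}
\cdot \prod_{v \in S}r(s,\tau_v,\Pi_{\psi,v})^{-1}.
\]
We evaluate at $s=x$, where $x-x_j \in \frac12\Z$.
By (L1), the denominators in the product over $j$ are finite and nonzero.
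The $j$-th numerator has a simple pole if $(\tau_j,b_j)$ is $(\tau,b)$ or $(\tau,b-2)$,
is a central value if $b_j=b-1$, and is finite and nonzero otherwise.
By (L2), the second factor in \eqref{GK} has order $m_\psi(\tau,0)$ if $b=2$, and order $0$ if $b>2$.
Lemma \ref{reduce} now gives the formula, with $\sum_vd_v$ taken over $S$.
By Corollary \ref{zero}, this sum does not change when $S$ is enlarged.
\end{proof}

\section{Proof of Theorems \ref{packet}, \ref{criterion} and \ref{simple}}
The main step is Proposition \ref{down}, which extracts analytic information from a nonzero constant term.
We first set up the bookkeeping of cuspidal exponents.

\subsection{Words of automorphic forms}\label{words}
A \emph{letter} is a representation $\tau[e]$, where $\tau$ is unitary cuspidal and $e$ is real.
Let $\varphi$ be an automorphic form on $G(V)$.
A sequence of letters $w=\rho_1[e_1]\cdots\rho_r[e_r]$ is a \emph{word} of $\varphi$ if
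$\rho_1[e_1] \boxtimes \dots \boxtimes \rho_r[e_r] \boxtimes \pi_c$
occurs in the cuspidal component of the constant term of $\varphi$ along some $P(X_1,\dots,X_r)$,
for some cuspidal representation $\pi_c$ of $G(V_0)$ (see \cite[I.3]{MW2}).
Here $V_0$ is not allowed to be the split quadratic plane.
Such a plane is decomposed further, and each of its two isotropic lines gives a word.
The \emph{partial sums} of $w$ are the numbers $\sum_{i \leq j}e_i\dim X_i$ for $1 \leq j \leq r$,
and the \emph{position} of this partial sum is $\sum_{i \leq j}\dim X_i$.
Words on general linear groups are defined in the same way.
\par

A nonzero form has at least one word, and it is cuspidal if and only if all its words are empty.
By Langlands' criterion \cite[I.4.11]{MW2},
it is square-integrable if and only if all partial sums of all its words are negative.
The \emph{segment} $[a,z]_\tau$ is the word $\tau[a]\tau[a+1]\cdots\tau[z]$, and its \emph{center} is $(a+z)/2$.
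It is the only word of $\Delta(\tau,z-a+1)[(a+z)/2]$.
\par

For any formal sum $\psi=\sum_i(\tau_i,2x_i+1)$, let $\supp(\psi)$ be the multiset of the letters of all the segments $[-x_i,x_i]_{\tau_i}$.
If $n(\cdot)$ is the multiplicity in $\supp(\psi)$, then
\begin{equation}\label{mult}
m_\psi(\tau,2x+1)=n(\tau[x])-n(\tau[x+1]).
\end{equation}
The \emph{support} of a word $w$ as above is the multiset $\sum_i(\rho_i[e_i]+\rho_i^*[-e_i])+\supp(\psi_c)$,
where $\psi_c$ is the parameter of $\pi_c$.
Let $\Aut_\pi \subset \Aut_2(G)$ be the isotypic component of a discrete representation $\pi$ with parameter $\psi$.
By \cite{JS}, every word of $\Aut_\pi$ has support $\supp(\psi)$.
In particular, its letters are of the form $\tau_i[e]$ with $e \in \frac12\Z$.
\par

The next lemma goes back to Langlands (cf.~\cite[\S 6]{Fr}).
\begin{lem}\label{lead}
\begin{enumerate}
\item
A nonzero automorphic form on $\GL_m(\A_E)$ has a word which is a concatenation of segments with non-increasing centers.
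\item
An automorphic form on $G(V)$ which is not square-integrable has a word $u_1\cdots u_tw_0$ with $t \geq 1$,
where the $u_i$ are segments with centers $y_1 \geq \dots \geq y_t \geq 0$,
and $w_0$ is a word of a discrete representation of a smaller group.
\end{enumerate}
\end{lem}
\begin{proof}
Consider the pairs $(P,\lambda)$, where $P=MN$ is a standard parabolic subgroup
and $\lambda$ is an exponent of $\varphi_P$ with $\re(\lambda)$ in the closed positive chamber.
Choose one with $|\re(\lambda)|$ maximal, and then with $P$ minimal.
By \cite{MW1}, it suffices to show that the $\lambda$-component of $\varphi_P$ is square-integrable on $M(F) \backslash M(\A)^1$.
\par

If it is not, there are $Q \subset P$ of corank one in $P$ and an exponent $\lambda+\nu$ of $\varphi_Q$
such that $\re(\nu)$ is a non-negative multiple of the corresponding fundamental weight of $M$.
Let $\xi$ be the point of the closed positive chamber of $\mathfrak{a}_Q^*$ nearest to $\re(\lambda+\nu)$.
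It is the projection of $\re(\lambda+\nu)$ to $\mathfrak{a}_{P'}^*$ for some $P' \supset Q$,
so it is the real part of an exponent of $\varphi_{P'}$.
Moreover
\[
|\xi|^2=|\re(\lambda+\nu)|^2-|\re(\lambda+\nu)-\xi|^2 \geq |\re(\lambda+\nu)|^2-|\re(\nu)|^2=|\re(\lambda)|^2.
\]
By maximality, equality holds. Hence $\xi=\re(\lambda)$, which forces $\re(\nu)=0$.
Then $(Q,\lambda+\nu)$ contradicts the minimality of $P$.
\end{proof}

A constant term on $\GL_m \times G(V_0)$ is a finite sum of products of automorphic forms on the two factors.
We may therefore apply Lemma \ref{lead} to an initial or a final part of a word, keeping the other part fixed.
For an initial part, we first project to a generalized Hecke eigenspace on $\GL_m$,
so that its multiset of letters is preserved \cite{JS}.

\begin{lem}\label{first}
Let $\pi$ be discrete with parameter $\psi$.
\begin{enumerate}
\item
The letters in any initial part of a word of $\Aut_\pi$ can be partitioned into segments with negative centers.
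\item
If a word of $\Aut_\pi$ begins with $\tau[-x]$, then $(\tau,2x+1)$ is a summand of $\psi$.
\end{enumerate}
\end{lem}
\begin{proof}
For (1), apply Lemma \ref{lead} (1) to the initial part. The first center is negative by Langlands' criterion, and so are the others.
\par

For (2), Lemma \ref{lead} (2) applied to the rest of the word gives a word $\tau[-x]u_1\cdots u_tw_0$, now with $t \geq 0$.
Suppose that $t \geq 1$ and $u_1=[a,z]_\rho$.
By (1), the letter $\rho[z]$ lies in a segment $[a',z']_\rho$ with $a'+z'<0$ made of letters of $\tau[-x]u_1$.
Since $a' \geq a-1$ and $z' \geq z$, the integer $a+z$ is at most $0$.
Thus all the $u_i$ have center $0$.
In every case, $\supp(\psi)=\tau[x]+\tau[-x]+\supp(\psi')$ for some formal sum $\psi'$.
Since $x>0$, \eqref{mult} gives $m_\psi(\tau,2x+1)=m_{\psi'}(\tau,2x+1)+1$.
\end{proof}

Finally, we recall the constant terms of Eisenstein series (\cite[II.1.7, IV.1.9]{MW2}, \cite{BL}).
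Let $\VV_0 \subset \Aut_2(G(V_0))$ be irreducible.
Let $\Eis(s,f)$ be the Eisenstein series attached to a flat section $f_s$ of $\Delta(\tau,c)[s] \rtimes \VV_0$.
Each cuspidal component of a constant term of $\Eis(s,f)$ is a finite sum of meromorphic terms,
obtained by applying intertwining operators to cuspidal components of constant terms of $f_s$.
Let $y$ be real, and let $[p,z]_\tau$ be the word of $\Delta(\tau,c)[y]$.
At $s=y$, the word of each term is a shuffle of three words
\begin{equation}\label{shuffle}
[p,z-j]_\tau, \qquad [-z,-z+j-1]_{\tau^*}, \qquad w_0,
\end{equation}
where $0 \leq j \leq c$ and $w_0$ is a word of $\VV_0$.
We call a term \emph{principal} if $j=0$ and the whole of $[p,z]_\tau$ comes first.
The principal terms are the cuspidal components of $f_s$ itself, so they are entire.
Hence the words of the Laurent coefficients of $\Eis(s,f)$ of negative degree at $s=y$ come from non-principal terms.
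We call these coefficients the \emph{polar coefficients}.

\subsection{Residual representations}
\begin{prop}\label{down}
Let $\pi$ be discrete with parameter $\psi$, and suppose that $\Aut_\pi$ contains a form which is not cuspidal.
Then there are a summand $(\tau,b)$ of $\psi$ with $x=(b-1)/2>0$,
a discrete representation $\pi_0$ of a smaller group with parameter $\psi_0$, and an embedding
\[
\pi \hookrightarrow \Delta(\tau,c)[-y] \rtimes \pi_0, \qquad x=y+(c-1)/2,
\]
such that one of the following holds.
\begin{enumerate}
\item[(a)]
We have $c=1$ and $\psi=\psi_0+(\tau,b)-(\tau,b-2)$, where $(\tau,0)$ is omitted,
and $\ord_{s=x}M(s,\tau,\pi_0) \geq 1$.
\item[(b)]
We have $c \geq 2$, $y=1/2$ and $\psi=\psi_0+(\tau,b)+(\tau,b-2)$,
and $\ord_{s=x}M(s,\tau,\pi_0) \geq 0$.
\end{enumerate}
\end{prop}
\begin{proof}
\emph{Step 1: the choice of a constant term.}
Let $-\mu<0$ be the largest partial sum of any word of $\Aut_\pi$, and let $m$ be the largest position at which it occurs.
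Let $P=P(U)$ be a corresponding parabolic subgroup, with $\dim U=m$.
We may take it to be standard, with Levi subgroup $M=\GL(U) \times G(V_0)$.
The space $V_0$ is not the split quadratic plane,
since otherwise one of its two isotropic lines would give a partial sum $\geq -\mu$ at position $m+1$.
So $P$ is maximal.
\par

Put $y=\mu/m$, and let $t$ be the function $\log|\det|_E$ on $\GL(U)$, extended to $G(\A)$ by the Iwasawa decomposition.
For $\varphi \in \Aut_\pi$, let $h(\varphi)$ be the component of $\varphi_P$ with exponent $e^{-yt}$.
In a word of $h(\varphi)$, a partial sum at a position $m'<m$ is at most $-\mu<-m'y$,
and one at a position $m'>m$ is less than $-\mu$.
By Langlands' criterion, $h(\varphi)$ is square-integrable on $M(F) \backslash M(\A)^1$.
The Casimir operator of $G$ acts on $\varphi$ by a scalar, and that of $M(\A)^1$ is semisimple on square-integrable forms.
So $d^2/dt^2$ acts semisimply on $h(\varphi)$.
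Since $y \not= 0$, no power of $t$ occurs in $h(\varphi)$.
\par

Choose an irreducible summand $\Delta(\tau,c) \boxtimes \VV_0$ of the discrete spectrum of $M$
on which $h$ has nonzero orthogonal projection, and let $\pi_0$ be the class of $\VV_0$.
This gives the required embedding.
Put $x=y+(c-1)/2$ and $k=m/c$.
Some word of $\Aut_\pi$ begins with $\tau[-x]$.
Hence $\tau$ is (conjugate) self-dual, $x,y \in \frac12\Z$, and $kx \geq \mu=kcy$.
The last inequality reads $(c-1)(1/2-y) \geq 0$, so that $c=1$ or $y=1/2$.
The word of $\Delta(\tau,c)[y]$ is $[p,x]_\tau$, where
\[
p=x \quad\text{if $c=1$}, \qquad p=1-x \quad\text{if $c \geq 2$}.
\]
The multiset $\supp(\psi)$ is obtained from $\supp(\psi_0)$ by adding the letters of $[p,x]_\tau$ and $[-x,-p]_\tau$.
By \eqref{mult}, this gives the stated relations between $\psi$ and $\psi_0$, with $b=2x+1$.
As $\psi$ is multiplicity-free, $(\tau,b)$ does not occur in $\psi_0$.
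By Lemma \ref{first} (2),
\begin{equation}\label{nofirst}
\text{no word of $\VV_0$ begins with $\tau[-x]$.}
\end{equation}

\emph{Step 2: the polar coefficients of $\Eis(s,f)$ at $s=y$ are square-integrable.}
Suppose that a shuffle of the three words \eqref{shuffle}, with $z=x$, begins with a segment $u=[a,a']_\rho$ with $a+a'>0$.
We show that the term is principal.
The segment $u$ is a shuffle of initial parts $u_1,u_2,u_3$ of the three words. We ask where its last letter comes from.
\begin{itemize}
\item
If it comes from $u_3$, then by Lemma \ref{first} (1) it lies in a segment with negative center made of letters of $u$.
But such a segment is $[a'',a']_\rho$ with $a'' \geq a$, a contradiction.
\item
If it comes from $u_2$, then $a \leq -x$ and $a' \leq -p$, so that $a+a' \leq -2y<0$, a contradiction.
\item
So it comes from $u_1=[p,a']_\tau$, and $a \leq p \leq a' \leq x$. Suppose that $a<p$.
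If $c \geq 2$, then $a \leq -x$ and $a+a' \leq 0$.
If $c=1$, then $u_3=[a,x-1]_\tau$ has negative sum, so that the integer $a+x=a+a'$ is at most $0$.
Both are impossible, so $a=p$ and $u=u_1$. Now $p+a'>0$ forces $a'=x$, and the term is principal.
\end{itemize}
Thus no word of a polar coefficient begins with a segment with positive center.
If a polar coefficient were not square-integrable, Lemma \ref{lead} (2) would give a word $u_1\cdots u_tw_0$ with $t \geq 1$ and all centers $0$.
This word has support $\supp(\psi)$, so that $\psi$ would have a repeated summand by \eqref{mult}.
This is impossible.
Hence the span $\RR$ of the polar coefficients, for all $f$, is a submodule of $\Aut_2(G)$.
\par

\emph{Step 3: a Maass--Selberg relation.}
We show that there is a constant $\kappa>0$ such that
\begin{equation}\label{green}
\Bigl(\Res_{s=y}\Eis(s,f),\ \varphi\Bigr)=\kappa\,(f_y,h(\varphi))_P
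\qquad\text{for $\varphi \in \Aut_\pi$},
\end{equation}
where $(\cdot,\cdot)_P$ is the inner product over $M(F) \backslash M(\A)^1 \times K$.
\par

Let $\Phi$ and $\varphi$ be automorphic forms such that, along each maximal parabolic subgroup,
the sum of an exponent of $\Phi$ and an exponent of $\varphi$ always has negative real part.
Then $\Phi\overline{\varphi}$ is integrable by \cite[I.4.1]{MW2}.
The inversion formula for Arthur's truncation operators $\Lambda^{T,Q}$ (\cite[Lemma 1.5]{Ar2}; see also \cite{JLR}) gives
\begin{equation}\label{trunc}
(\Phi,\varphi)=\sum_Q I_Q(\Phi_Q,\varphi_Q),
\qquad
I_Q(\alpha,\beta)=\int_{N_Q(\A)M_Q(F) \backslash G(\A)}\Lambda^{T,Q}\alpha(g)\,\overline{\beta(g)}\,\chi_Q(H_Q(g)-T)\,dg.
\end{equation}
Here $Q$ runs over the standard parabolic subgroups, $T$ is a fixed sufficiently regular point,
and $\chi_Q$ is the characteristic function of the positive chamber of $\mathfrak{a}_Q$.
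The function $\Lambda^{T,Q}\alpha$ is rapidly decreasing on $M_Q(F) \backslash M_Q(\A)^1$.
So $I_Q(\alpha,\beta)$ converges when the sums of exponents are negative on the edges of this chamber,
and it does so locally uniformly in holomorphic families.
\par

Consider the nonempty initial parts of the words \eqref{shuffle}.
Those of the second and third words have negative sums.
Those of the first have sums $\leq 0$, except for $[p,x]_\tau$ itself, whose sum is $\mu$.
Hence every partial sum of a shuffle is less than $\mu$, except for that of a principal term at position $m$.
All partial sums for $\varphi \in \Aut_\pi$ are at most $-\mu$.
Therefore \eqref{trunc} applies to $\Phi=\Eis(s,f)$ when $s<y$ is close to $y$.
Moreover $(\Eis(s,f),\varphi)=0$, because the Casimir eigenvalue of $\Eis(s,f)$ is not constant in $s$.
\par

For $Q \subset P$, write $\Eis(s,f)_Q=(f_s)_Q+\Eis'_Q(s)$. For the other $Q$, put $\Eis'_Q(s)=\Eis(s,f)_Q$. We obtain
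\[
0=\sum_Q I_Q(\Eis'_Q(s),\varphi_Q)
+\sum_{Q \subset P}I_Q((f_s)_Q,\varphi_Q-h(\varphi)_Q)
+\sum_{Q \subset P}I_Q((f_s)_Q,h(\varphi)_Q).
\]
In the first two sums, the exponents stay in the range of convergence near $s=y$.
So the second sum is holomorphic at $y$, and the first converges locally uniformly on a punctured disc around $y$.
By Cauchy's formula and \eqref{trunc}, the residue of the first sum is the left side of \eqref{green}.
In the third sum, we integrate first along $\mathfrak{a}_P$.
The integrand depends on $t$ through $e^{(s-y)t}$,
and the domain is $t>\ell_Q(H)$, where $\ell_Q$ is an affine function of the remaining variable $H \in \mathfrak{a}_Q^P$.
This integration gives $e^{(s-y)\ell_Q(H)}/(y-s)$.
By \eqref{trunc} for the group $M$, the residue of the third sum is $-\kappa(f_y,h(\varphi))_P$,
where $\kappa$ depends only on the measures. This proves \eqref{green}.
\par

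\emph{Step 4: the intertwining operator.}
Choose $f$ such that \eqref{green} is nonzero for some $\varphi$,
and let $\varphi_1 \not= 0$ be the component of $\Res_{s=y}\Eis(s,f)$ in $\Aut_\pi$.
Since $\Aut_2(G)$ is semisimple, $\varphi_1 \in \RR$.
By \eqref{green}, we have $\kappa(f_y,h(\varphi_1))_P=(\varphi_1,\varphi_1) \not= 0$.
Hence $\varphi_1$, and therefore some polar coefficient, has a word beginning with $\tau[-x]$.
\par

Consider the constant term of the Eisenstein series along the stabilizer of a $k$-dimensional isotropic subspace,
projected to the cusp forms on $\GL_k$.
Its terms are of three kinds, according to which of the three words \eqref{shuffle} supplies the first letter.
Since $p \not= -x$, and by \eqref{nofirst}, only the second kind can supply $\tau[-x]$.
There is a single term of this kind, so it has a pole at $s=y$ for some section $f$.
To describe it, write $U=Y \oplus X$ with $\dim X=k$.
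One takes the constant term of $f_s$ along $P(Y,X)$, which is a section of
\[
\Delta(\tau,c-1)[s-\tfrac12] \times \tau[s+\tfrac{c-1}{2}] \rtimes \VV_0,
\]
applies the operators
\[
P(Y,X) \rightarrow P(Y,X^*) \rightarrow P(X^*,Y),
\]
and forms the Eisenstein series on $G(Y \oplus V_0 \oplus Y^*)$ from $\Delta(\tau,c-1)[s-\frac12] \boxtimes \VV_0$.
The first arrow is induced from $M(s+\frac{c-1}{2},\tau,\pi_0)$.
\par

If $c=1$, then $Y=0$ and the term is $M(s,\tau,\pi_0)f_s$. This gives (a).
If $c \geq 2$, then $y=1/2$.
The last Eisenstein series is holomorphic at $s=1/2$, since this point is on the unitary axis (\cite[VI.2]{MW2}, \cite{BL}).
The local integrals of the second arrow converge at $s=1/2$, and its unramified factor is
\[
L^S(2s,\tau \times \tau^\vee)/L^S(2s+c-1,\tau \times \tau^\vee).
\]
So it has at most a simple pole.
Hence the first arrow cannot have a zero at $s=1/2$. This gives (b).
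\end{proof}

\subsection{Proof}\label{proof}
Let $\pi$ be discrete with parameter $\psi$.
First, suppose that $\pi$ is cuspidal, and let $(\tau,b)$ be a summand of $\psi$ with $x=(b-1)/2>0$.
If $M(s,\tau,\pi)$ had a pole at $s=x$, so would the Eisenstein series on $G'$ built from a cuspidal realization of $\tau \boxtimes \pi$.
Its residue would be square-integrable \cite[IV.3.11]{MW2}, with support $\supp(\psi)+\tau[x]+\tau[-x]$.
By \eqref{mult}, the parameter of this residue would contain $(\tau,b)$ twice, contrary to Desideratum \ref{weak}.
So there is no pole, and Proposition \ref{order} gives
\[
D(\pi;\tau,b) \geq m_\psi(\tau,b)=1.
\]

Next, suppose that $\pi$ is residual.
Take $(\tau,b)$, $c$, $y$ and $\pi_0$ as in Proposition \ref{down}, and put $p=x-c+1$.
Writing $L_v(s)=L(s,\tau_v \times \tau_v^\vee)$, we have
\[
\frac{r(s,\tau_v,\Pi_{\psi,v})}{r(s,\tau_v,\Pi_{\psi_0,v})}
=\frac{L_v(s-x)}{L_v(s-p+1)} \cdot \frac{L_v(s+p)}{L_v(s+x+1)}.
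\]
At $s=x$, the four arguments are $0$, $c$, $2y$ and $2x+1$.
The last three are at least $1$, so this ratio has order $\ord_{s=0}L_v(s)$.
By Lemmas \ref{reduce} and \ref{sub}, it follows that $d_v(\pi;\tau,b)=d_v(\pi_0;\tau,b)$ for every $v$.
The parameters $\psi$ and $\psi_0$ have the same summands of the form $(\tau',b-1)$.
Hence, by Proposition \ref{order} for $\pi_0$,
\[
D(\pi;\tau,b)=D(\pi_0;\tau,b)=m_{\psi_0}(\tau,b)+m_{\psi_0}(\tau,b-2)-\ord_{s=x}M(s,\tau,\pi_0).
\]
In case (a), the right side is at most $0+1-1$.
In case (b), both multiplicities are zero and the order is non-negative.
So $D(\pi;\tau,b) \leq 0$ in both cases.
\par

Every discrete representation is cuspidal or residual, and the two conclusions exclude each other.
This proves Theorem \ref{criterion} and the first assertion of Theorem \ref{packet}.
The integers $D(\pi;\tau_i,b_i)$ depend only on $\psi$ and the representations $\pi_v^+$,
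which are determined by the $L$-parameters of the $\pi_v$.
This completes the proof of Theorem \ref{packet}.
Corollary \ref{base} follows from Corollary \ref{zero}.

\subsection{Poles of $L$-functions}
We prove Theorem \ref{simple}.
After twisting $\tau$ by a unitary character, it suffices to consider a real point $p \geq 1/2$.

\begin{lem}\label{speh}
Let $\pi$ and $\tau$ be cuspidal and unitary, let $c \geq 1$, and put $y=p+(c-1)/2$ with $p \geq 1/2$.
Then $\ord_{s=y}M(s,\Delta(\tau,c),\pi) \leq 1$.
\end{lem}
\begin{proof}
We use induction on $c$. Put $z=p+c-1$, and form $\Eis(s,f)$ with a cuspidal realization of $\pi$,
so that $w_0$ is empty in \eqref{shuffle}.
A term with a given $j$ is obtained by applying $M(s+\frac{c-j}{2},\Delta(\tau,j),\pi)$,
and then moving letters $\tau^*[-e]$ to the left of letters $\tau[e']$, where $e+e' \geq 2p+1 \geq 2$.
These moves are given by convergent integrals.
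By the induction hypothesis, the terms with $j<c$ have at most simple poles at $s=y$.
\par

Suppose that the term with $j=c$ has a pole of order $n \geq 2$.
Then so does $\Eis(s,f)$ by \cite[I.4.10]{MW2}. Write $\Eis(s,f)=\sum_{i \geq -n}\Eis_i(s-y)^i$.
The only word of $\Eis_{-n}$ is $[-z,-p]_{\tau^*}$, so that $\Eis_{-n}$ is square-integrable.
Its $l$-th partial sum is $-k(z+\dots+(z-l+1))$.
The $l$-th partial sum of any word of $\Eis_{-n+1}$ is at most $k(p+\dots+(p+l-1))$,
with strict inequality for $l=c$, because $\Eis_{-n+1}$ is a polar coefficient.
Hence $\Eis_{-n+1}\overline{\Eis_{-n}}$ is integrable, and the same holds for derivatives of the two forms.
\par

The Casimir operator $\Omega$ acts on $\Eis(s,f)$ by a quadratic polynomial $\omega(s)$,
whose critical point is on the imaginary axis. So $\omega'(y) \not= 0$, and
\[
(\Omega-\omega(y))\Eis_{-n}=0, \qquad (\Omega-\omega(y))\Eis_{-n+1}=\omega'(y)\Eis_{-n}.
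\]
Since $\Omega$ is symmetric, $\omega(y)$ is real, and pairing the second equation with $\Eis_{-n}$ gives
$\omega'(y)(\Eis_{-n},\Eis_{-n})=0$. This is a contradiction.
\end{proof}

Fix $S$, and apply \eqref{GK} to $\sigma=\Delta(\tau,c)$ at $s=y$.
Take $c$ so large that $L^S(s,\tau \times \pi^\vee)$ and the factors $L(s,\tau_v \times (\pi_v^+)^\vee)$ for $v \in S$
are finite and nonzero at $s=p+c$.
Then the first factor in \eqref{GK} has order $\ord_{s=p}L^S(s,\tau \times \pi^\vee)$.
The second is a product of ratios $L^S(u)/L^S(u+1)$ at points $u \geq 2p \geq 1$,
where $L^S(u)$ is $L^S(u,\tau,R)$ or $L^S(u,\tau \times (\tau^*)^\vee)$.
Its order is non-negative by (L1) and (L2).
By Lemmas \ref{reduce} and \ref{nonzero}, the operator at $v \in S$ has order at least
\[
\ord_{s=y}r(s,\Delta(\tau_v,c),\pi_v^+)=\ord_{s=p}L(s,\tau_v \times (\pi_v^+)^\vee)=\ord_{s=p}L(s,\tau_v \times \pi_v^\vee).
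\]
The last equality holds because the rest of the $L$-parameter of $\pi_v$ contributes no pole in $\re(s) \geq 1/2$.
Adding these orders and using Lemma \ref{speh}, we obtain $\ord_{s=p}L(s,\tau \times \pi^\vee) \leq 1$.
This completes the proof of Theorem \ref{simple}.

\subsection{Remark}\label{remark}
We end with the local terms.
As an example, let $G=\SO(5)$ be split and $\psi=(\mathbf{1},2)+(\sigma,1)$,
where $\sigma$ is a cuspidal representation of $\mathrm{PGL}_2(\A)$.
A local component $\pi_v$ either has the $L$-parameter of $\Pi_{\psi,v}$, in which case $d_v=0$,
or is tempered, in which case $d_v=1$.
So $D(\pi;\mathbf{1},2)$ is the number of tempered components plus the order of vanishing of $L(s,\sigma)$ at $s=1/2$.
Theorem \ref{criterion} then gives back the description of the Saito--Kurokawa cusp forms in \cite{PS}.
\par

In general, by Lemma \ref{reduce}, $d_v$ is the order of vanishing at $s=(b-1)/2$ of
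$J(\tau_v[s] \rtimes \pi_v)$ normalized by means of $\psi_v$.
One expects that $d_v \geq 0$.
At finite places this is the holomorphy studied by M{\oe}glin in \cite{M2}.
We have neither proved nor used it.
Whenever it holds, Theorem \ref{criterion} becomes a local-global principle:
$\pi$ is residual if and only if there is an $i$ with $b_i \geq 2$ such that
$d_v(\pi;\tau_i,b_i)=0$ for all $v$, and $L(\frac12,\tau_i \times \tau_j^\vee) \not= 0$ for all $j$ with $b_j=b_i-1$.
For the computation of the order of $J(\sigma_1[s],\sigma_2)$ from multisegments at finite places, see Droschl \cite{Dr}.

\end{document}
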